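# Big Seifert Dehn fillings and distance one

Claude

*Autonomous unpublished manuscript*

### Introduction

Let $M$ be a compact 3-manifold whose boundary is a torus. Each Dehn filling of $M$ determines a subvariety of the $\mathrm{PSL}_2(\mathbf C)$-representation variety of $\pi_1(M)$, consisting of the representations which kill the filling slope. The way two such subvarieties meet restricts the distance between the two slopes. Boyer and Zhang [8] developed this idea through their theory of Culler-Shalen seminorms. For hyperbolic $M$ they proved that two slopes whose fillings are reducible, big Seifert, or of finite fundamental group are at distance at most five, provided that neither filling is $\mathbf RP^3\#\mathbf RP^3$ or a union of two twisted $I$-bundles over the Klein bottle.

In this paper we obtain the optimal form of their theorem. No filling has to be excluded, and the distance is at most **one** unless both fillings have finite fundamental group. In that case the sharp bound is known to be three [9].

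The main new tool is a local statement (Theorem 4.2). Suppose that a representation factors through two fillings and is nontrivial on the boundary. If the representation varieties of both fillings are smooth there, then one of them locally contains the other. The proof uses Poincaré duality with coefficients in $\mathbf C[t]/(t^m)$, and so also rules out tangencies of high order.

Section 1 states the results and relates them to earlier work. Section 2 collects the background. Sections 3, 4 and 5 treat representations of Seifert groups, the local theorem, and actions on trees. The distance bounds are proved in Sections 6, 7 and 8, and Section 9 shows that they are sharp.

## 1. The main results

Throughout, $M$ is a compact, connected, orientable 3-manifold with torus boundary whose interior is hyperbolic of finite volume. Equivalently, $M$ is simple and non-Seifert. We write $M(r)$ for the filling along a slope $r$, and $\Delta(r_1,r_2)$ for the geometric intersection number of two slopes. We use the geometrization theorem freely.

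Following [8], a closed Seifert manifold is *big* if it has no Seifert fibration over the 2-sphere with at most three cone points. A slope $r$ is called *reducible*, *big Seifert* or *finite* if $M(r)$ is reducible, is big Seifert, or has finite fundamental group.

Since [8, Th. 1.1], the sharp bounds have been known for three of the six pairs of types. They are 1 for two reducible slopes [13], 1 for a reducible and a finite slope [6], and 3 for two finite slopes [9].

The other three pairs involve a big Seifert slope. An irreducible big Seifert manifold is toroidal, so such a slope is within distance 3 of a reducible slope [18], [21]; see [4] for refinements. Two such slopes are within distance 3 by [7, Th. 1.2]. When the base orbifold has a large deformation space, Boyer, Gordon and Zhang [5] used closed essential surfaces to obtain the bound 1 against finite and reducible slopes. Their bound against a Seifert slope is 1 when the surface is nonseparating, and 3 in general. The base orbifolds $\mathbf RP^2(p,q)$ and the Klein bottle escape that method. For character variety estimates on such fillings see [8, §8] and [3].

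THEOREM 1.1. *Let $r_1$ and $r_2$ be slopes on $\partial M$, each of which is reducible, big Seifert or finite. Then*
$$\Delta(r_1,r_2)\le\begin{cases}3&\text{if both slopes are finite,}\\ 1&\text{otherwise.}\end{cases}$$
*The bound is attained for each of the six pairs of types.*

The new content lies in the following three statements.

THEOREM 1.2. *If $r_1$ is big Seifert and $r_2$ is finite, then $\Delta(r_1,r_2)\le1$.*

THEOREM 1.3. *If $r_1$ is big Seifert and $r_2$ is reducible, then $\Delta(r_1,r_2)\le1$.*

THEOREM 1.4. *If $r_1$ and $r_2$ are big Seifert, then $\Delta(r_1,r_2)\le1$.*

Theorem 1.2 replaces the bound 5 in [8, Th. 1.5 (2)] by 1 and removes its exceptional cases, as anticipated there. Seifert slopes which are neither big nor finite are outside the scope of these theorems, and the bound 1 fails for them (see §9).

*Proof of Theorem* 1.1. The inequalities follow from Theorems 1.2–1.4 and [6], [9], [13]. Sharpness is shown in [12] for two reducible slopes, in [8, Ex. 7.8] for a reducible and a finite slope, and in [9] for two finite slopes. The other cases are Examples 9.1 and 9.2. □

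COROLLARY 1.5. *At most three slopes on $\partial M$ are reducible or big Seifert, and at most five are reducible, big Seifert or finite.*

*Proof.* At most three slopes can be pairwise at distance one. There are at most five finite slopes by [9]. If some slope is reducible or big Seifert, take it to be $1/0$. The other slopes in question are then integers differing pairwise by at most 3, so there are at most four of them. □

## 2. Preliminaries

From now until the end of §8 we fix slopes $r_1,r_2$ with
$$n=\Delta(r_1,r_2)\ge2 .$$
Put $W_i=M(r_i)$, and let $K_i\subset W_i$ be the core of the filling solid torus. Let $\alpha_i\in\pi_1(\partial M)$ represent $r_i$, and complete it to a basis $\{\alpha_i,\gamma_i\}$. Thus $\gamma_i$ represents $K_i$ in $W_i$. Set
$$Q=\pi_1(M)/\langle\!\langle\alpha_1,\alpha_2\rangle\!\rangle=\pi_1(W_i)/\langle\!\langle\gamma_i^{\,n}\rangle\!\rangle\qquad(i=1,2).$$
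The image of $\pi_1(\partial M)$ in $Q$ is generated by $\gamma_1$, and also by $\gamma_2$.

The only reducible big Seifert manifold is $\mathbf RP^3\#\mathbf RP^3$. On an irreducible big Seifert manifold $W$ we fix a fibration, and use the following notation:

- $B$ is the base orbifold, $|B|$ its underlying surface, and $\Gamma=\pi_1^{\rm orb}(B)$;
- $w:\Gamma\to\{\pm1\}$ is the orientation character;
- $h\in\pi_1(W)$ is the class of a regular fibre.

Then $\Gamma=\pi_1(W)/\langle h\rangle$ and $ghg^{-1}=h^{w(g)}$. The orbifold $B$ is either hyperbolic and not of the form $S^2(p,q,r)$, or is the torus, the Klein bottle, $S^2(2,2,2,2)$ or $\mathbf RP^2(2,2)$ [15, Ch. VI]. When $W=W_i$ we write $B_i,\Gamma_i,h_i$.

LEMMA 2.1. *Let $W$ be irreducible and big Seifert, and let $S\subset W$ be a closed, connected, orientable, incompressible surface of genus at least two.*

(1) *$B$ is hyperbolic and does not have exactly one cone point. If $B=\mathbf RP^2(p,q)$, then $p=q$.*

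(2) *The image of $\pi_1(S)$ has finite index in $\Gamma$.*

(3) *A loop in $W\setminus S$ is trivial or of infinite order in $\Gamma$.*

*Proof.* The surface is isotopic to a horizontal one [15, VI.34]. It therefore covers $B$, and the rational Euler number of $W$ vanishes [14, §2.1]. This gives (1) and (2). The components of $W\setminus S$ are $I$-bundles. Their groups are hyperbolic surface groups, so they are torsion free and meet the normal subgroup $\langle h\rangle$ trivially. This gives (3). □

The next two lemmas are due to Scharlemann [19], Wu [20] and Culler, Gordon, Luecke and Shalen [10]. See [8, Lemma 2.3, Cor. 2.2 and the proof of Prop. 4.10] for these formulations.

LEMMA 2.2. *Let $Z$ be a compact, connected, orientable, irreducible, $\partial$-irreducible 3-manifold. Let $T$ be a torus component of $\partial Z$, with $\partial Z\neq T$ and $Z\not\cong T\times I$. Suppose that $r,r'$ are slopes on $T$ with $\Delta(r,r')\ge2$, and that $Z(r)$ is $\partial$-reducible. Then $Z(r')$ is irreducible. If $Z(r')$ is $\partial$-reducible, there is an essential annulus from $\partial Z\setminus T$ to $T$ whose slope on $T$ has distance one from both $r$ and $r'$.*

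LEMMA 2.3. *Suppose that $b_1(M)=1$ and that $W_2$ is reducible. Then $W_2$ is $S^1\times S^2$, or $W_2$ is a connected sum of two nontrivial lens spaces, or $M$ contains a closed essential surface which remains incompressible in $W_1$.*

Let $G=\mathrm{PSL}_2(\mathbf C)$, with Lie algebra $\mathfrak g$. For a finitely generated group $\Pi$, let $R(\Pi)$ be the scheme $\mathrm{Hom}(\Pi,G)$ and $X(\Pi)$ the character variety. For a manifold $Y$, put $R(Y)=R(\pi_1(Y))$. The tangent space of $R(\Pi)$ at $\rho$ is the cocycle space $Z^1(\Pi;\mathrm{Ad}\rho)$. Thus $R(\Pi)$ is smooth at $\rho$ exactly when $\dim_\rho R(\Pi)=\dim Z^1(\Pi;\mathrm{Ad}\rho)$. In that case every deformation of $\rho$ over $\mathbf C[t]/(t^m)$ extends over $\mathbf C[[t]]$.

An action on a tree is *nontrivial* if it has no global fixed point. An element is *elliptic* if it fixes a point, and *hyperbolic* otherwise.

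LEMMA 2.4 (Culler-Shalen theory; [8, Prop. 4.2]). *An ideal point of a curve in $X(\Pi)$ determines a nontrivial action of $\Pi$ on a tree. An element $g$ is elliptic if and only if $\mathrm{tr}^2g$ is finite at the ideal point.*

The following device is familiar from the study of generalized triangle groups [1], [2].

LEMMA 2.5. *Let $H_1,H_2$ be subgroups of $G$, and suppose that $\omega\in H_1*H_2$ is not conjugate into a factor. Given $c\in\mathbf C$, there is a representation of $H_1*H_2$, conjugate on each factor to the inclusion, under which $\omega$ has trace $\pm c$.*

*Proof.* Write $\omega$ cyclically as $x_1y_1\cdots x_ky_k$, with nontrivial $x_j\in H_1$ and $y_j\in H_2$. Conjugate the factors so that no letter fixes $\infty$. Now conjugate $H_2$ by $z\mapsto z+s$. The trace of $\omega$ is a polynomial in $s$. Up to sign, its coefficient of $s^{2k}$ is the product of the lower left entries of the letters, which is nonzero. □

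LEMMA 2.6. *For $i=1,2$, let $\varphi_i:\pi_1(W_i)\to\mathrm{Isom}(\mathbf R)$ send $\gamma_i$ to a nontrivial translation. Then the linear parts of $\varphi_1$ and $\varphi_2$ are distinct characters $\pi_1(M)\to\{\pm1\}$.*

*Proof.* Otherwise the translation parts are cocycles $z_1,z_2$ on $\pi_1(M)$ with the same twisted coefficients, and these coefficients are untwisted on $\partial M$. Since $z_i(\alpha_i)=0$, the class $z_1\cup z_2\in H^2(M;\mathbf R)$ takes the value $\pm z_1(\alpha_2)z_2(\alpha_1)/n\ne0$ on $[\partial M]$. But $[\partial M]=0$ in $H_2(M)$. □

## 3. Representations of Seifert groups

Call a representation $\rho$ in $G$ *degenerate* if there is a nonzero $v\in\mathfrak g$ with $\mathrm{Ad}\rho(g)v=\pm v$ for all $g$. Equivalently, its image is conjugate into one of the groups
$$\mathcal N=\{z\mapsto\lambda z^{\pm1}\},\qquad \{z\mapsto\pm z+\mu\}.$$
Nondegeneracy is an open condition. A nondegenerate representation has a 3-dimensional conjugacy class. Its image is nonabelian and has no nontrivial normal cyclic subgroup.

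We use the presentations
$$\pi_1(\text{Klein bottle})=\langle a,b\mid aba^{-1}b\rangle,\qquad \pi_1^{\rm orb}(\mathbf RP^2(p,q))=\langle a,b\mid (ab)^p,(ab^{-1})^q\rangle .$$
In the second, $a$ and $b$ are one-sided simple curves meeting once. For Euclidean $B$, let $L\subset\Gamma$ be the translation lattice. It is $\langle a^2,b\rangle$ for the Klein bottle and $\langle a^2,b^2\rangle$ for $\mathbf RP^2(2,2)$.

LEMMA 3.1. *Let $W$ be irreducible and big Seifert, and let $\rho\in R(W)$ be nondegenerate. Then $\rho(h)=1$, the orbifold $B$ is hyperbolic, and $R(W)$ is smooth at $\rho$ of dimension*
$$3-3\chi(|B|)+2k,$$
*where $k$ is the number of cone points whose generators have nontrivial image.*

*Proof.* The subgroup $\langle h\rangle$ is normal, so $\rho(h)=1$. In each of the four Euclidean cases, $L$ is generated by two normal cyclic subgroups and $\Gamma/L$ is abelian. Such a group has no nondegenerate representation, so $B$ is hyperbolic.

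A cocycle $z$ satisfies $\mathrm{Ad}\rho(g)z(h)=w(g)z(h)$, whence $z(h)=0$. So $\pi_1(W)$ and $\Gamma$ have the same cocycles. Nondegeneracy gives $H^0(\Gamma;\mathfrak g)=0$. By duality it also gives $H^2(\Gamma;\mathfrak g)\cong H^0(\Gamma;\mathfrak g\otimes w)^*=0$. The Euler characteristic of $H^*(\Gamma;\mathfrak g)$ is $3\chi(|B|)-2k$, so $Z^1$ has the stated dimension.

On the other hand, the standard presentation exhibits $R(\Gamma)$ near $\rho$ as a fibre of a map to $G$ from a manifold of dimension $3(2-\chi(|B|))+2k$. Hence $\dim_\rho R(W)\ge\dim Z^1$. □

Suppose now that $B=\mathbf RP^2(p,q)$ is hyperbolic, so that $p,q\ge2$ and $\max(p,q)\ge3$. Put $\kappa=2\cos(\pi/p)+2\cos(\pi/q)>0$. For each $u\in\mathbf C^*$, choose noncommuting matrices $a,b\in\mathrm{SL}_2(\mathbf C)$ with
$$\mathrm{tr}\,a=u,\qquad\mathrm{tr}\,b=\kappa/u,\qquad\mathrm{tr}\,ab=2\cos(\pi/p).$$
This is possible even when the character is reducible, because $ab\neq\pm I$. The identity $\mathrm{tr}\,ab+\mathrm{tr}\,ab^{-1}=\mathrm{tr}\,a\,\mathrm{tr}\,b$ gives $\mathrm{tr}\,ab^{-1}=2\cos(\pi/q)$. We therefore obtain a representation $\rho_u:\Gamma\to G$ in which $ab$ and $ab^{-1}$ have orders exactly $p$ and $q$.

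LEMMA 3.2. *Each $\rho_u$ is nondegenerate, and $R(W)$ is smooth of dimension 4 at $\rho_u$.*

*Proof.* The image contains an element of finite order at least 3, so it is not conjugate into $\{z\mapsto\pm z+\mu\}$. If it lay in $\mathcal N$, then $a$ and $b$, having nonzero traces, would be diagonal and would commute. Now apply Lemma 3.1. □

When $W=W_i$, write the image of $\gamma_i$ in $\Gamma_i$ as a word in $a,b$. Its trace is a Laurent polynomial $P(u)$. If $P(u)=2\cos(j\pi/\ell)$, where $\ell$ divides $n$ and $0<j<\ell$, then $\rho_u$ is a representation of $Q$ which is nontrivial on $\gamma_i$.

## 4. The intersection of two representation varieties

In this section $W_1$ and $W_2$ are arbitrary fillings. We regard $R(W_1)$ and $R(W_2)$ as subschemes of $R(M)$, with intersection $R(Q)$. Fix $\rho\in R(Q)$ with $\rho(\gamma_1)\ne1$. Then $\rho(\pi_1(\partial M))$ is a nontrivial finite cyclic group, which we take to be diagonal. Put $H=\mathrm{diag}(1,-1)$.

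Let $\sigma$ be a deformation of $\rho$ over a local algebra, which may be Artinian, formal or analytic. The coordinate axes lift uniquely to eigenlines of $\sigma(\gamma_1)$, and $\sigma(\pi_1(\partial M))$ preserves each of these. After a conjugation congruent to the identity, we therefore have
$$\sigma(\delta)=\rho(\delta)\exp(\lambda_\sigma(\delta)H)\qquad(\delta\in\pi_1(\partial M)),$$
where $\lambda_\sigma$ is a homomorphism to the maximal ideal. Define functions $a_i(\sigma)=\lambda_\sigma(\alpha_i)$ on the germ of $R(M)$. The subscheme $R(W_i)$ is defined by $a_i=0$. In particular, $R(Q)$ is cut out of each $R(W_i)$ by one equation, and we have the following.

LEMMA 4.1. *For $i=1,2$,*
$$\dim_\rho R(W_i)\le\dim_\rho R(Q)+1,\qquad \dim Z^1(\pi_1(W_i);\mathrm{Ad}\rho)\le\dim Z^1(Q;\mathrm{Ad}\rho)+1 .$$

The next theorem is related to the multiplicity calculation of [8, Lemma 6.1], which treats a finite filling. The vanishing of the boundary cup product is classical. See [11] for the pairing, and [16] for another application to intersections of character varieties.

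THEOREM 4.2. *Suppose that $R(W_1)$ and $R(W_2)$ are both smooth at $\rho$. Then one of their germs at $\rho$ contains the other. In particular*
$$\dim_\rho R(Q)=\min\{\dim_\rho R(W_1),\dim_\rho R(W_2)\}.$$

*Proof.* Suppose not. Then $a_2$ vanishes to a finite order $m_1$ on $R(W_1)$ at $\rho$, and $a_1$ vanishes to a finite order $m_2$ on $R(W_2)$. We may assume that $m=m_1\ge m_2$.

*Claim.* There are formal arcs $\sigma_1$ in $R(W_1)$ and $\sigma_2$ in $R(W_2)$, based at $\rho$ and congruent modulo $t^m$, such that $a_2(\sigma_1)$ and $a_1(\sigma_2)$ both have order exactly $m$.

*Proof of the Claim.* Choose $\sigma_1$ with $a_2(\sigma_1)$ of order $m$. This condition depends only on the tangent vector of $\sigma_1$: it says that the leading form of $a_2$ does not vanish on that vector. If $m=1$, choose $\sigma_2$ in the same way.

Suppose that $m\ge2$. Modulo $t^m$, the arc $\sigma_1$ lies in $R(W_2)$. By smoothness, this truncation extends to an arc $\sigma_2$ in $R(W_2)$, and $a_1(\sigma_2)$ has order at least $m$. If the order exceeded $m$, then $\sigma_2$ modulo $t^{m+1}$ would extend to an arc $\sigma_3$ in $R(W_1)$, with $a_2(\sigma_3)\equiv0$ modulo $t^{m+1}$. Since $m\ge2$, the arcs $\sigma_3$ and $\sigma_1$ have the same tangent vector. Hence $a_2(\sigma_3)$ has order $m$, a contradiction. □

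Conjugate both arcs so that $\sigma_1$ is diagonal on $\pi_1(\partial M)$. Then conjugate $\sigma_2$ by an element congruent to $I$ modulo $t^m$, so that it too is diagonal there. Let $A=\mathbf C[t]/(t^m)$, and let $\sigma$ be the common reduction of the two arcs to $A$. Define $\xi,\eta:\pi_1(M)\to\mathfrak g\otimes A$ by
$$\xi(g)\equiv\frac{d\sigma_1(g)}{dt}\,\sigma_1(g)^{-1}\pmod{t^m},\qquad \sigma_2(g)\sigma_1(g)^{-1}\equiv I+t^m\eta(g)\pmod{t^{2m}}.$$
Both are cocycles for $\mathrm{Ad}\,\sigma$. On $\pi_1(\partial M)$ they are the homomorphisms
$$\xi=\frac{d\lambda_{\sigma_1}}{dt}H,\qquad\eta=t^{-m}(\lambda_{\sigma_2}-\lambda_{\sigma_1})H .$$
Thus $\xi(\alpha_1)=0$, while $\xi(\alpha_2)$ is a unit times $mt^{m-1}H$, and $\eta(\alpha_1)$ is a unit times $H$.

Pair the coefficients by the trace form. The resulting class $\xi\cup\eta\in H^2(M;A)$ satisfies
$$n\,\langle\xi\cup\eta,[\partial M]\rangle=\pm\,\mathrm{tr}\big(\xi(\alpha_1)\eta(\alpha_2)-\xi(\alpha_2)\eta(\alpha_1)\big)=(\text{unit})\cdot t^{m-1}.$$
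This is nonzero in $A$, which is impossible because $[\partial M]=0$ in $H_2(M)$. □

## 5. Actions on trees

The first proposition is a version, for arbitrary actions, of [8, Prop. 4.10] and [10, Prop. 1.6.1].

PROPOSITION 5.1. *Let $\{i,j\}=\{1,2\}$. Suppose that $\pi_1(W_i)$ acts nontrivially on a tree, with $\gamma_i$ elliptic. Then $M$ contains a closed, connected, orientable surface $S$ of genus at least two such that $\pi_1(S)$ fixes a point of the tree, and either*

(1) *$S$ is incompressible in $W_i$, or*

(2) *$W_j$ is irreducible and $S$ is incompressible in $W_j$.*

*Proof.* Call a closed orientable surface $F\subset M$ *adequate* if the fundamental group of each component of $W_i\setminus F$ fixes a point of the tree. Since $\gamma_i$ is elliptic, the usual construction of a surface dual to the action yields an adequate surface. Adequate surfaces are nonempty, because the action is nontrivial.

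Choose an adequate $F$ which minimizes first the sum of the squares of the genera of its components, and then the number of components. Adequacy is preserved by compression in $M$. It is also preserved by deleting a component which bounds a ball or solid torus in $W_i$, together with all components inside it. Hence $F$ is incompressible in $M$, and its components have genus at least two.

Cut $M$ along $F$, and let $Z$ be the piece containing $\partial M$. All pieces are irreducible and $\partial$-irreducible. If $Z(r_i)$ is $\partial$-irreducible, any component of $F$ satisfies (1). Otherwise $Z(r_j)$ is irreducible by Lemma 2.2. If it is also $\partial$-irreducible, any component of $F$ satisfies (2).

In the remaining case, Lemma 2.2 gives an annulus from $\partial Z\setminus\partial M$ to $\partial M$ whose slope has distance one from $r_i$. Let $V$ be a regular neighbourhood in $Z(r_i)$ of this annulus together with the filling solid torus. Then $V$ is a solid torus meeting $\partial Z(r_i)$ in a longitudinal annulus. Pushing $F$ across $V$ gives a surface $F'\subset M$ isotopic to $F$ in $W_i$. So $F'$ is adequate and has the same complexity as $F$.

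The closure of $Z(r_i)\setminus V$ lies in $Z$ and is homeomorphic to $Z(r_i)$, so it contains a compressing disk for its boundary. This disk compresses either $F'$ or $F$ in $M$, contrary to minimality. □

*Definition.* Suppose that $W_i$ is irreducible and big Seifert. We say that $K_i$ *binds* if $\gamma_i$ is hyperbolic in every nontrivial action of $\Gamma_i$ on a tree.

COROLLARY 5.2. *Suppose that $W_i$ is irreducible and big Seifert, and that $\Gamma_i$ acts nontrivially on a tree with $\gamma_i$ elliptic. Then alternative* (2) *of Proposition* 5.1 *holds. In particular, $K_i$ binds if $r_j$ is reducible or finite.*

*Proof.* In alternative (1), Lemma 2.1 (2) would give a finite index subgroup of $\Gamma_i$ fixing a point. Then $\Gamma_i$ would fix a point. □

For the rest of this section, $W_1$ is irreducible and big Seifert, and $r_2$ is reducible, finite or big Seifert. Let $\bar Q$ be the quotient of $Q$ obtained by killing $h_1$, and also $h_2$ if $W_2$ is irreducible and big Seifert. Any quotient of $Q$ without nontrivial normal cyclic subgroups is a quotient of $\bar Q$.

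COROLLARY 5.3. (1) *$\bar Q$ has no nontrivial action on a tree, and $X(\bar Q)$ is finite.*

(2) *Let $\sigma\in R(Q)$ be nondegenerate. If $\sigma$ is irreducible, or if $B_1=\mathbf RP^2(p,q)$, then $\dim_\sigma R(Q)=3$.*

*Proof.* (1) The element $\gamma_1$ has finite order in $\bar Q$, so it is elliptic in any action. If an action is nontrivial, Corollary 5.2 shows that $W_2$ is irreducible and contains an incompressible surface $S$ of genus at least two whose group fixes a point. Then $W_2$ is big Seifert, and $\pi_1(S)$ has finite index image in $\bar Q$ by Lemma 2.1 (2). This is a contradiction. Finiteness follows from Lemma 2.4.

(2) Representations of $Q$ near $\sigma$ are nondegenerate, so they factor through $\bar Q$. By (1) they all have the character of $\sigma$. If $\sigma$ is irreducible, they are conjugate to $\sigma$. If $\sigma$ is reducible, they are determined by the images of $a$ and $b$. These lie in a common Borel subgroup and have prescribed eigenvalues, so they vary in a set of dimension at most $1+2$. □

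LEMMA 5.4. *Suppose that $K_1$ binds. Then one of the following holds.*

(1) *$B_1=\mathbf RP^2(p,q)$ is hyperbolic, and $P$ has poles at both $0$ and $\infty$.*

(2) *$B_1$ is the Klein bottle. Then $H_1(W_1)\cong\mathbf Z\oplus T$ with $|T|=4$, and the $\mathbf Z$-coordinate of $\gamma_1$ is even and nonzero. There are two homomorphisms $\Gamma_1\to\mathrm{Isom}(\mathbf R)$, with linear parts $1$ and $w$, which send $\gamma_1$ to nontrivial translations.*

(3) *$B_1=\mathbf RP^2(2,2)$. Then $H_1(W_1)\cong(\mathbf Z/4)^2$. There are two homomorphisms $\Gamma_1\to\mathrm{Isom}(\mathbf R)$, with distinct nontrivial linear parts, which send $\gamma_1$ to nontrivial translations.*

*In cases* (2) *and* (3), *for each prime $\ell$ dividing $n$, the group $Q$ has a finite quotient containing $(\mathbf Z/\ell)^2$. If $n$ is even, $Q$ also surjects onto $\mathbf Z/4\times\mathbf Z/2$.*

*Proof.* Suppose that $B_1$ is hyperbolic and not $\mathbf RP^2(p,q)$. By Lemma 3.1, $X(\Gamma_1)$ has dimension at least two at the character of a holonomy representation. It therefore contains a curve on which $\mathrm{tr}^2\gamma_1$ is constant. By Lemma 2.4, $K_1$ does not bind; this observation is used in [5].

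If $B_1$ is the torus or $S^2(2,2,2,2)$, then $\Gamma_1$ has a quotient $\mathbf Z$ or $D_\infty=\mathbf Z/2*\mathbf Z/2$ in which $\gamma_1$ has finite order. Again $K_1$ does not bind.

If $B_1=\mathbf RP^2(p,q)$ is hyperbolic, the characters of the $\rho_u$ form a curve. Since $\mathrm{tr}\,a=u$ and $\mathrm{tr}\,b=\kappa/u$, both $u=0$ and $u=\infty$ are ideal points. Lemma 2.4 gives (1).

For the Klein bottle, killing $b$ or $a^2$ gives the quotients $\mathbf Z$ and $D_\infty$. For $\mathbf RP^2(2,2)$, killing $a^2$ or $b^2$ gives two quotients $D_\infty$. Each acts on a line, and $\gamma_1$ must act as a nontrivial translation. In particular $\gamma_1\in L$.

The group $H_1(W_1)$ is generated by $a,b,h$, with $2h=0$. The other relations are $2b\in\langle h\rangle$ for the Klein bottle, and $2a+2b=2a-2b=h$ for $\mathbf RP^2(2,2)$. This proves (2) and (3).

Finally $\gamma_1^n\in\ell L$, so $\Gamma_1/\ell L$ is a quotient of $Q$, and it contains $L/\ell L$. The presentations show that $\Gamma_1/2L$ surjects onto $\mathbf Z/4\times\mathbf Z/2$. □

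## 6. Proof of Theorem 1.2

Suppose that $r_1$ is big Seifert, $r_2$ is finite and $n\ge2$. By [6], $W_1$ is irreducible. By Corollary 5.2, $K_1$ binds.

The Sylow subgroups of $\pi_1(W_2)$ are cyclic or generalized quaternion. So no quotient of this group contains $(\mathbf Z/\ell)^2$ for an odd prime $\ell$, and it does not surject onto $\mathbf Z/4\times\mathbf Z/2$. This excludes cases (2) and (3) of Lemma 5.4. Hence $B_1=\mathbf RP^2(p,q)$ is hyperbolic, and $P$ takes every complex value at least twice, counted with multiplicity.

Fix a prime $\ell$ dividing $n$. Each solution of

(6.1) $\qquad P(u)=2\cos(j\pi/\ell),\qquad0<j<\ell,$

gives a nondegenerate representation $\rho_u$ of $\pi_1(W_2)$. Such a representation kills the central fibre class of the spherical manifold $W_2$, and its image is neither cyclic nor dihedral. Hence $W_2$ is as in one of the rows below, and $\rho_u$ is faithful on the orbifold group. The last column counts the faithful representations of that group up to conjugacy.

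| base of $W_2$ | orbifold group | order of $H_1(W_2)$ | representations |
|---|---|---|---|
| $S^2(2,3,3)$ | $A_4$ | odd | 1 |
| $S^2(2,3,4)$ | $S_4$ | $2m$, with $m$ prime to 6 | 1 |
| $S^2(2,3,5)$ | $A_5$ | prime to 30 | 2 |

The two representations of $A_5$ give an element of order 5 different squared traces.

*Case* 1. $\ell=2$. The orientation character $w$ of $\Gamma_1$ factors through $Q$, so $H_1(W_2)$ has even order. We are in the second row, and $w$ is the composition of $\rho_u$ with the sign character of $S_4$. Thus $a$ and $b$ map to transpositions in the quotient $S_3$. These are distinct, since they generate $S_3$. It follows that $\rho_u(ab)$ and $\rho_u(ab^{-1})$ have order 3, so $p=q=3$.

Now $\Gamma_1$ surjects onto $(\mathbf Z/3)^2$, and hence so does $\pi_1(M)$. Therefore $H_1(W_2;\mathbf Z/3)\ne0$, contrary to the table.

*Case* 2. $\ell$ is odd. Every solution $u_0$ of (6.1) is simple. Indeed, $\rho_{u_0}$ is irreducible, so we may choose $\rho_u$ analytically near $u_0$. If $P'(u_0)=0$, then $\rho_u(\gamma_1^n)$ is trivial to first order. The derivative of the family is then a cocycle on the finite group $\pi_1(W_2)$, and hence a coboundary. This is impossible, since $\mathrm{tr}^2\rho_u(a)=u^2$ has nonzero derivative.

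Thus (6.1) has at least $2(\ell-1)$ distinct solutions. The character of $\rho_u$ determines $u^2$, so we obtain at least $\ell-1$ conjugacy classes of representations. By the table, $\ell=3$, the orbifold group is $A_5$, and both of its representations occur among the $\rho_u$.

The traces of $ab$ and $ab^{-1}$ do not depend on $u$, so neither $p$ nor $q$ equals 5. Hence $p,q\in\{2,3\}$, and one of them is 3. Then $\Gamma_1$ surjects onto $\mathbf Z/3$. This surjection factors through $Q$ because $3$ divides $n$. So $H_1(W_2;\mathbf Z/3)\neq0$, contrary to the table. □

## 7. Proof of Theorem 1.3

Suppose that $r_1$ is big Seifert, $r_2$ is reducible and $n\ge2$. By [13], $W_1$ is irreducible. By Corollary 5.2, $K_1$ binds.

*Case* 1. $B_1=\mathbf RP^2(p,q)$ is hyperbolic. Choose $u$ with $P(u)=2\cos(\pi/n)$, and put $\rho=\rho_u$. Then $\rho$ is a nondegenerate representation of $Q$, and $\rho(\gamma_2)$ has order $n$. In particular $\pi_1(W_2)$ is nonabelian. So $W_2=Y_1\#Y_2$ with neither summand equal to $S^3$, and $R(W_2)=R(Y_1)\times R(Y_2)$.

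We first show that $\rho$ is nontrivial on both summands. Suppose that it is trivial on $\pi_1(Y_2)$. There is a nontrivial representation $\rho'$ of $\pi_1(Y_2)$ in $G$. This is clear if $H_1(Y_2)\ne0$. Otherwise it follows from Zentner's theorem [22] that every integral homology sphere other than $S^3$ has an irreducible $\mathrm{SL}_2(\mathbf C)$-representation.

Let $H_1$ and $H_2$ be the images of $\rho$ and $\rho'$, and let $\omega\in H_1*H_2$ be the image of $\gamma_2$. Killing $H_2$ takes $\omega$ to an element of order $n$. Let $\mathcal O\subset R(W_2)$ be the product of the conjugacy classes of $\rho|\pi_1(Y_1)$ and $\rho'$. It is a manifold of dimension at least $3+2$, consisting of nondegenerate representations.

If $\omega$ is conjugate into a factor, then $\omega^n=1$ and $\mathcal O\subset R(Q)$. Otherwise Lemma 2.5 shows that the hypersurface $\mathrm{tr}^2\gamma_2=4\cos^2(\pi/n)$ in $\mathcal O$ is nonempty, and it lies in $R(Q)$. Either possibility contradicts Corollary 5.3 (2).

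So both restrictions $\rho_j=\rho|\pi_1(Y_j)$ are nontrivial, and their conjugacy classes have dimension at least 2. By Lemma 4.1 and Corollary 5.3 (2), $\dim_\rho R(W_2)\le4$. Consequently $R(Y_j)$ has dimension exactly 2 at $\rho_j$, and so does the conjugacy class of $\rho_j$. The latter fact means that $\rho_j$ is diagonalizable or unipotent.

If $\rho_j$ were unipotent, it would have the form $g\mapsto\exp(z(g)v)$, with $z:\pi_1(Y_j)\to\mathbf C$ a nonzero homomorphism. Varying $v\in\mathfrak g$ would give a 3-dimensional family. So $\rho_j$ is diagonalizable. Moreover $b_1(Y_j)=0$, since otherwise its diagonal character could be varied, again giving a 3-dimensional family.

Thus $\mathrm{Ad}\rho_j=1\oplus\chi\oplus\bar\chi$ for a character $\chi$ of finite order. The first summand has no cocycles, and the other two have complex conjugate spaces of cocycles. It follows that $\dim Z^1(\pi_1(W_2);\mathrm{Ad}\rho)$ is even. By Lemmas 4.1 and 3.2 it is at most 5, so it equals 4. Hence $R(W_2)$, like $R(W_1)$, is smooth of dimension 4 at $\rho$. Theorem 4.2 now gives $\dim_\rho R(Q)=4$, contrary to Corollary 5.3 (2).

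*Case* 2. $B_1$ is the Klein bottle or $\mathbf RP^2(2,2)$. By Lemma 5.4, no nonzero class in $H^1(W_1;\mathbf Z)$ vanishes on $\gamma_1$, so $b_1(M)=1$. The same lemma shows that $Q$ is not cyclic. By Lemma 2.1, $W_1$ contains no incompressible surface of genus at least two. Lemma 2.3 therefore shows that $W_2$ is a sum of two lens spaces, say
$$\pi_1(W_2)=\langle x,y\mid x^l,y^m\rangle,\qquad l\ge m\ge2 .$$
Since $W_2$ contains no incompressible surface of genus at least two either, Proposition 5.1 shows that $\gamma_2$ is hyperbolic in every nontrivial action of $\pi_1(W_2)$ on a tree.

*Claim.* If $n$ is odd, then $l\ge3$. If $n$ is even, then $4$ divides both $l$ and $m$.

*Proof of the Claim.* No quotient of $D_\infty$ contains $(\mathbf Z/\ell)^2$ for an odd prime $\ell$. So the first assertion follows from Lemma 5.4.

Let $n$ be even. Then $\alpha_1\equiv\alpha_2$ modulo 2, so $W_1$ and $W_2$ have the same characters with values in $\{\pm1\}$. Lemma 5.4 now shows that $l$ and $m$ are even, and that $H_1(W_1)$ is $\mathbf Z\oplus\mathbf Z/4$ or $(\mathbf Z/4)^2$.

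Two distinct nontrivial such characters vanish on $\gamma_1$. For $\mathbf RP^2(2,2)$ this is Lemma 5.4 (3). For the Klein bottle, take $w$ and the linear part of the quotient map $\pi_1(W_2)\to\mathbf Z/2*\mathbf Z/2\subset\mathrm{Isom}(\mathbf R)$. That map sends $\gamma_2$ to a nontrivial translation. So its linear part vanishes on $\pi_1(\partial M)$, and differs from $w$ by Lemma 2.6.

Hence $\gamma_1\in2H_1(W_1)$, and $H_1(Q)=H_1(W_1)/\langle n\gamma_1\rangle$ surjects onto $(\mathbf Z/4)^2$. Since $H_1(Q)$ is a quotient of $\mathbf Z/l\times\mathbf Z/m$, the Claim follows. □

For $\tau\in\mathbf C$, represent $x$ and $y$ by noncommuting matrices with
$$\mathrm{tr}\,x=2\cos(\pi/l),\qquad\mathrm{tr}\,y=2\cos(\pi/m),\qquad\mathrm{tr}\,xy=\tau .$$
As $l\ge3$, this representation can be degenerate only if $m=2$ and $\tau=0$. The trace of $\gamma_2$ is a polynomial in $\tau$, which is nonconstant by Lemma 2.5.

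If $n$ is odd, this polynomial takes one of the two distinct values $\pm2\cos(\pi/n)$ at some $\tau\ne0$. If $n$ is even, it takes the value $2\cos(\pi/n)$ somewhere, and $m\ge4$. In both cases we obtain a nondegenerate representation of $Q$, and hence of $\pi_1(W_1)$. This contradicts Lemma 3.1, since $B_1$ is Euclidean. □

## 8. Proof of Theorem 1.4

Suppose that both slopes are big Seifert and that $n\ge2$. By Theorem 1.3, both fillings are irreducible. The results of §5 therefore apply with the indices in either order.

LEMMA 8.1. *Suppose that $B_i$ is hyperbolic, is not $\mathbf RP^2(p,q)$, and does not have exactly one cone point. Then $\gamma_i$ has finite order in $\Gamma_i$.*

*Proof.* Suppose that $\gamma_i$ has infinite order. There is no surjection $\Gamma_i\to\mathbf Z^2$ killing $\gamma_i$. Otherwise we could also kill the other fibre class, and obtain a surjection $\bar Q\to\mathbf Z$, contrary to Corollary 5.3.

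Fix a hyperbolic structure on $B_i$, and regard $\Gamma_i$ as a subgroup of $\mathrm{PGL}_2(\mathbf R)\subset G$. We claim that the geodesic of $\gamma_i$ crosses a geodesic $\beta$ which is either a two-sided simple closed curve, or a simple arc joining two cone points of order 2.

If there are no cone points, the first paragraph shows that $b_1(B_i)\le2$. So $B_i$ is the connected sum of three projective planes, and $\gamma_i$ is nonzero in rational homology. Cutting $B_i$ along a suitable one-sided geodesic gives a one-holed torus. That geodesic is rationally null-homologous, so the geodesic of $\gamma_i$ enters the interior of the torus. It crosses a simple closed geodesic there.

Suppose that there are at least two cone points. For each simple arc $\delta$ joining distinct cone points, let $\beta_\delta$ be the boundary of a regular neighbourhood of $\delta$. As $B_i$ is neither $S^2(p,q,r)$ nor $\mathbf RP^2(p,q)$, the curve $\beta_\delta$ is essential and bounds no Möbius band without cone points. So its geodesic is of one of the two required kinds.

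Finitely many arcs $\delta$ cut $|B_i|$ into disks. Hence every essential simple closed curve in the complement of the cone points meets some $\delta$ essentially, and then it meets $\beta_\delta$ essentially. Thus the curves $\beta_\delta$ fill $B_i$, and every closed geodesic crosses one of their geodesics. This proves the claim.

We now use the complex twist deformation along $\beta$. The lifts of $\beta$ are disjoint lines in $\mathbf H^2$, and their stabilizers preserve the orientation of $\mathbf H^2$. We can therefore assign, equivariantly, to each transversely oriented lift a unit infinitesimal translation $v\in\mathfrak g$ along it, which changes sign with the transverse orientation. Choose a base point $o$ on the axis of $\gamma_i$ and off the lifts. For $z\in\mathbf C$, the formula
$$\sigma_z(g)=\exp(zv_1)\cdots\exp(zv_k)\,g$$
defines a representation of $\Gamma_i$. Here $v_1,\dots,v_k$ belong to the lifts crossed, in order, by the segment from $o$ to $go$.

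For $g=\gamma_i$ we have $k\ge1$, and the trace of $\sigma_z(\gamma_i)$ is a Laurent polynomial in $e^{z/2}$. The coefficient of $e^{\pm kz/2}$ is $\mathrm{tr}(E_1\cdots E_k\gamma_i)$, where $E_j$ is the projection onto the corresponding eigenline of $v_j$. Distinct lifts have no common endpoint, so both of these coefficients are nonzero. Hence the trace equals $2\cos(\pi/n)$ for some $z$, and then $\sigma_z\in R(Q)$.

The representation $\sigma_z$ is the inclusion on the stabilizer of the complementary region containing $o$, and this group is nonelementary. So $\sigma_z$ is irreducible and nondegenerate. By continuity in $z$, it is nontrivial on every cone point generator. Lemma 3.1 gives $\dim_{\sigma_z}R(W_i)\ge5$. By Lemma 4.1, $\dim_{\sigma_z}R(Q)\ge4$, contrary to Corollary 5.3 (2). □

LEMMA 8.2. *If $B_1=\mathbf RP^2(p,q)$ is hyperbolic, then $P$ does not take the value $2\cos(\pi/n)$ on $\mathbf C^*$.*

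*Proof.* Suppose that it does, and let $\rho$ be the corresponding $\rho_u$. By Lemma 3.1, both $R(W_1)$ and $R(W_2)$ are smooth at $\rho$, the first of dimension 4. Theorem 4.2 and Corollary 5.3 (2) show that $\dim_\rho R(W_2)=3$. In the notation of Lemma 3.1, this says that $3\chi(|B_2|)=2k$.

If $k=0$, then $\rho$ factors through the group of a torus or Klein bottle, and so is degenerate. Hence $|B_2|$ is a sphere. As $W_2$ is big, there are at least four cone points, and $B_2$ is hyperbolic by Lemma 3.1.

By Lemma 8.1, $\gamma_2$ is conjugate in $\Gamma_2$ to a power of a cone point generator. That generator survives in $\Gamma'=\Gamma_2/\langle\!\langle\gamma_2^n\rangle\!\rangle$, because $\rho(\gamma_2)\ne1$. So $\Gamma'$ is the group of a sphere with at least four cone points. This orbifold is hyperbolic, since $\Gamma'$ has the nondegenerate representation $\rho$. Then $\Gamma'$ is a quotient of $\bar Q$ with an infinite character variety, contrary to Corollary 5.3 (1). □

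*Proof of Theorem* 1.4. There are two cases.

*Case* 1. Both $K_1$ and $K_2$ bind. A Laurent polynomial with poles at $0$ and $\infty$ takes every value. So by Lemmas 5.4 and 8.2, each base is the Klein bottle or $\mathbf RP^2(2,2)$.

If both bases are Klein bottles, the two homomorphisms with trivial linear part contradict Lemma 2.6.

Suppose that both are $\mathbf RP^2(2,2)$. By Lemma 5.4 (3), the three nontrivial characters $\pi_1(W_1)\to\{\pm1\}$ vanish on $\pi_1(\partial M)$. They are therefore also the three such characters of $\pi_1(W_2)$. For each $i$, two of the three are linear parts as in Lemma 5.4 (3). The two pairs overlap, contrary to Lemma 2.6.

Suppose finally that $B_1$ is the Klein bottle and $B_2=\mathbf RP^2(2,2)$. Then $b_1(M)=1$, and $\alpha_1$ is a torsion class in $H_1(M)$. Let $k\ge2$ be the divisibility of $\gamma_1$ in $H_1(M)/\mathrm{torsion}\cong\mathbf Z$. By duality, a generator of $H_2(M,\partial M)$ has boundary $\pm k\alpha_1$, so $\alpha_1$ has order $k$. The torsion subgroup of $H_1(M)$ thus has order $4k$. Hence
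$$16=|H_1(W_2)|=nk\cdot4k\ge32,$$
which is absurd.

*Case* 2. One of the knots, say $K_2$, does not bind. By Corollary 5.2, $W_1$ contains an incompressible surface of genus at least two disjoint from $K_1$, so Lemma 2.1 applies. In particular $B_1$ is hyperbolic.

If $\gamma_1$ were trivial in $\Gamma_1$, then $\Gamma_1$ would be a quotient of $\bar Q$ with an infinite character variety. So $\gamma_1$ has infinite order. Lemmas 2.1 and 8.1 now give $B_1=\mathbf RP^2(p,p)$ with $p\ge3$.

Put $c=2\cos(\pi/n)\in[0,2)$. By Lemma 8.2, $P-c$ has no zero in $\mathbf C^*$. So
$$P(u)=c+Cu^k\qquad\text{for some }C\ne0\text{ and }k\in\mathbf Z .$$
Interchanging $a$ and $b$ replaces $u$ by $\kappa/u$, so we may assume that $k\ge0$.

For each $s>0$ there is a hyperbolic structure on $B_1$ in which $a$ has length $s$. Its holonomy is conjugate to $\rho_u$ with $u=2i\sinh(s/2)$. To see this, lift the holonomies of $a$ and $b$ so that $\mathrm{tr}\,a=u$ and $\mathrm{tr}\,ab=2\cos(\pi/p)$. Then $\mathrm{tr}\,ab^{-1}=\pm2\cos(\pi/p)$, and the sign is positive because $\mathrm{tr}\,a\,\mathrm{tr}\,b\ne0$. If $s'>0$ is the length of $\gamma_1$ in this structure, then

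(8.3) $\qquad P(u)^2=\begin{cases}4\cosh^2(s'/2)>4&\text{if }w(\gamma_1)=1,\\-4\sinh^2(s'/2)<0&\text{if }w(\gamma_1)=-1.\end{cases}$

At $u_0=2\cos(\pi/p)$ the character is realized by a unitary diagonal matrix $a$ and $b=I$. So $P(u_0)\in[-2,2]$. By (8.3), $P$ is not constant, and therefore $k>0$.

Let $s\to0$. Then $P(u)^2\to c^2\in[0,4)$. By (8.3), this forces $w(\gamma_1)=-1$, $c=0$ and $s'\to0$. In particular $n=2$. By the collar lemma, the geodesic of $\gamma_1$ does not cross $a$. It cannot lie in the complement of $a$, which is orientable. So $\gamma_1$ is conjugate in $\Gamma_1$ to a power of $a$. It follows that
$$\Gamma_1/\langle\!\langle a^2\rangle\!\rangle\cong\mathbf Z/2*\mathbf Z/p$$
is a quotient of $Q$. Since $p\ge3$, this group has no nontrivial normal cyclic subgroup, so it is a quotient of $\bar Q$. It acts nontrivially on a tree, contrary to Corollary 5.3 (1). □

## 9. Sharpness

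Let $N$ be the exterior of the three-component chain link studied by Martelli and Petronio, with their slope conventions. We need the following facts from [17, Ths. 1.2 and 1.3]. For each integer $k\ge2$:

- $N(-3/2,k)$ is hyperbolic. Its slope $\infty$ gives a lens space of order $3k+2$. Its slopes $-3$ and $0$ give Seifert manifolds over $S^2(2,3,k+1)$ and $S^2(2,3,2k+5)$.
- $N(k,-4-k)$ is hyperbolic. Its slope $\infty$ gives a lens space of order $k^2+4k+1$. Its slope $0$ gives $\mathbf RP^3\#L(3,1)$, and its slope $-2$ gives a Seifert manifold over $S^2(3,k+2,k+2)$.

*Example* 9.1. Let $M_0=N(-3/2,3j-1)$ with $j\ge1$. The lens space filling shows that $H_1(M_0;\mathbf Z/3)\cong\mathbf Z/3$ and that this group is generated by a peripheral class. So the connected 3-fold cyclic cover $M$ of $M_0$ has one boundary torus.

The base orbifolds $S^2(2,3,3j)$ and $S^2(2,3,6j+3)$ of the two Seifert fillings have 3-fold cyclic covers. Hence the slopes $-3$ and $0$ lift to $\partial M$. They generate a sublattice of index 3, so their lifts are at distance one. The corresponding fillings of $M$ are Seifert manifolds over
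$$S^2(2,2,2,j)\qquad\text{and}\qquad S^2(2,2,2,2j+1).$$
For $j=1$, the first has finite noncyclic fundamental group and the second is big. For $j\ge2$, both are big. Thus Theorems 1.2 and 1.4 are sharp.

*Example* 9.2. Let $M_0=N(2j-2,-2j-2)$ with $j\ge2$. In the same way, $M_0$ has a double cover $M$ with one boundary torus, on which the slopes $0$ and $-2$ lift to slopes at distance one. The first filling of $M$ is a double cover of $\mathbf RP^3\#L(3,1)$, and is reducible. The second is a Seifert manifold over $S^2(3,3,j,j)$. Thus Theorem 1.3 is sharp.

The word "big" cannot be dropped from Theorem 1.1. By [17, Th. 1.3], the slopes $0$ and $-3$ on the hyperbolic manifold $N(-1/2,-7/2)$ give Seifert manifolds over $\mathbf RP^2(2,3)$ and $S^2(2,5,5)$. Our arguments do not settle the following question.

*Question* 9.3. Is the distance between a big Seifert slope and an arbitrary Seifert slope on a hyperbolic manifold always at most three?
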